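\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Meq}{M_{\mathrm{eq}}}
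\newcommand{\Wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Logarithmic hysteresis for slowly time-dependent\\ singular SPDEs on large tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the dynamical $\Phi^4_d$ model on a torus of dimension $d\in\{2,3\}$, at fixed noise intensity, in an external field swept through zero at a small rate $\eps$. We prove that deep in the two-phase region, the area of the hysteresis loop and the switching field both have the order $(\log\eps^{-1})^{-1/(d-1)}$ predicted by droplet theory. This holds on all sufficiently large tori if $d=2$, and on sufficiently large tori of size at most polynomial in $\eps^{-1}$ if $d=3$. The upper bound on the area is valid for all parameters and all volumes. We also show that the log-Sobolev constant of the $\Phi^4_d$ measure on a torus of side $L$ is at least $\exp(-CL^{d-1})$, which matches the known upper bound.
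\end{abstract}

\leftline{\small 2020 {\it Mathematics Subject Classification.\/} 60H15, 82C26 (primary), 60H17, 81T08 (secondary)}

\section{Introduction}

The subject of this work is the singular stochastic partial differential equation (SPDE)
\begin{equation}\label{eq:intro}
 \dd\phi(t,x)=\bigl[\Delta\phi(t,x)+a\phi(t,x)-\Wick{\phi(t,x)^3}+\eps t\bigr]\dd t+\sigma\,\dd W(t,x)
\end{equation}
on a torus of side $L$ and dimension $d\in\{2,3\}$. Here $\dd W$ is space-time white noise, $\Wick{\phi^3}$ is the renormalised cube, and $\eps t$ is a slowly increasing external field. Solutions were constructed by Giuseppe Da Prato and Arnaud Debussche for $d=2$ \cite{DPD}, and by Martin Hairer for $d=3$ \cite{Hairer}.

If $a>0$ and $\sigma=0$, a solution starting on the negative equilibrium branch follows it until the branch ends in a fold, and then jumps. Sweeping the field back produces a hysteresis loop, whose area tends to a positive constant as $\eps\to0$, with a correction of order $\eps^{2/3}$ \cite{JGRM}. Nils Berglund and Barbara Gentz analysed the effect of weak noise on this loop for one-dimensional SDEs \cite{BG}. Their sample-path approach was extended to SPDEs by Berglund and Rita Nader, first in dimension one \cite{BN1}, and then to singular equations in dimension two \cite{BN2}. Concentration estimates for $d=3$ were obtained in \cite{Faure}. All these results concern weak noise on a fixed domain.

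For a magnet the natural regime is different: the noise intensity is fixed, the system is large, and $\eps\to0$. Early simulations suggested that the loop area then obeys a power law \cite{RKP}, and the exponents of mean-field models are still being discussed \cite{YZ}. Thomas and Dhar \cite{TD} predicted a much slower decay (see also \cite{SRN}). In a field $h>0$, the negative phase decays through droplets of radius of order $1/h$, which appear after a time $\exp(ch^{-(d-1)})$. Equating this time with $1/\eps$ suggests that the switching field and the loop area are both of order
\begin{equation}\label{eq:TD}
 (\log\eps^{-1})^{-1/(d-1)}\;.
\end{equation}

For the low-temperature Ising model in a constant field, this lifetime was established by Roberto Schonmann \cite{Sch}, and its exact exponential rate in dimension two by Schonmann and Senya Shlosman \cite{SS}. These proofs use extremal boundary conditions and the bounded energy cost of a spin flip. Neither is available for a distribution-valued field. For $\Phi^4_d$, two results are closest to ours. Ajay Chandra, Trishen Gunaratnam and Hendrik Weber \cite{CGW} showed that at low temperature and zero field, the spectral gap for $d=3$ is at most $\exp(-cL^{d-1})$. Roland Bauerschmidt and Benoit Dagallier \cite{BD} proved a log-Sobolev inequality whose constant is controlled by the susceptibility. In the two-phase region, their bound is of order $\exp(-CL^d)$.

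Here we prove the law \eqref{eq:TD} for the SPDE \eqref{eq:intro}. Theorem~\ref{thm:upper} gives the upper bound on the area for all parameters. Theorems~\ref{thm:lower} and~\ref{thm:switch} give the matching lower bound and locate the switching field, for large $a$. Corollary~\ref{cor:life} is the counterpart of Schonmann's theorem, and Theorem~\ref{thm:LSI} closes the gap between the exponents in \cite{CGW} and \cite{BD}. To our knowledge, none of these results was known for a singular SPDE. We do not identify the constants in front of \eqref{eq:TD}.

For the upper bounds, we replace boundary conditions by a noisy observation of the field near a grid of hyperplanes. Its precision is graded in such a way that the cells of the grid decouple at a cost of surface order, uniformly in the cut-off. This builds on stochastic localisation \cite{CE}, on the inequality of Jian Ding, Jian Song and Rongfeng Sun \cite{DSS} as used in \cite{BD}, and on the classical bisection method \cite{Mar}. For the lower bounds we use a restricted ensemble, as in \cite{Sch}. Ours is defined by a weak penalty which preserves reflection positivity, and which yields a measure dominating the initial state.

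Section~\ref{sec:results} describes the model and states the results. The upper bounds are proved in Section~\ref{sec:upper} and the lower bounds in Section~\ref{sec:lower}. Appendix~\ref{app:known} states the known inequalities that we use, and Appendix~\ref{app:tech} contains two technical proofs.

\section{Set-up and main results}\label{sec:results}

\subsection{The renormalised SPDE and its lattice approximations}\label{ssec:setup}

Multiplying $\phi$ by $\sqrt2/\sigma$, we are led to equations of the form
\begin{equation}\label{eq:SPDE}
 \dd\phi=\bigl[\Delta\phi+a\phi-\lambda\Wick{\phi^3}+h(t)\bigr]\dd t+\sqrt2\,\dd W\;,
\end{equation}
with $\lambda=\sigma^2/2$. We assume that
\begin{itemize}
\item $x\in(\R/L\Z)^d$, where $d\in\{2,3\}$ and $L\in\{2,4,8,\dots\}$;
\item $a\in\R$, $\lambda>0$ and $H>0$ are fixed;
\item the field $h(t)$ is deterministic and takes values in $[-H,H]$.
\end{itemize}

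For a dyadic mesh $\delta$, let $\Lambda$ be the lattice $\delta(\Z+\frac12)^d$ modulo $L$. We write $\int f=\delta^d\sum_{x\in\Lambda}f(x)$ and $|\Lambda|=L^d$, and measure distances in the supremum norm. A \emph{cell} $\square$ is a unit cube with integer corners. We write $\phi_Q$ for the average of $\phi$ over a cube $Q$, and set $\Phi=\int\phi$. Let $\sC_m$ be the kernel of $(-\Delta+m^2)^{-1}$ on $\Lambda$, and define the counterterm
\[
 b_\delta(m)=3\lambda\sC_m(0)-6\lambda^2\int\sC_m^3\;.
\]
For a mass profile $V:\Lambda\to\R_+$ and a field $g:\Lambda\to\R$, we put
\[
 \cH_{V,g}(\phi)=\int\Bigl[\frac12|\nabla\phi|^2+\frac\lambda4\phi^4+\frac12\bigl(V-a-b_\delta(1)\bigr)\phi^2-g\phi\Bigr]\;.
\]
Let $\mu_{V,g}\propto\e^{-\cH_{V,g}}$ be the Gibbs measure, $Z(V,g)$ its normalisation, and $\av{\cdot}_{V,g}$ its expectation. We abbreviate $\mu_h=\mu_{0,h}$ and $\av{\cdot}_h=\av{\cdot}_{0,h}$. The kernel $G_V(x,z)=\av{\phi(x)\phi(z)}_{V,0}$ is also viewed as an operator on $L^2(\Lambda)$.

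Equation \eqref{eq:SPDE} is understood as the limit $\delta\to0$ of
\begin{equation}\label{eq:lattice}
 \dd\phi=-D\cH_{0,h(t)}(\phi)\,\dd t+\sqrt2\,\dd W\;,
\end{equation}
where $D$ is the gradient in $L^2(\Lambda)$. For fixed $L$, the measures $\mu_h$ and the solutions started from them converge in law, see \cite{GRS,DPD,Park,HM,ZZ}. By Girsanov's theorem, this convergence is unaffected by the time-dependent field, or by a smooth bounded drift depending on the cell averages. Other choices of the counterterm amount to a bounded shift of $a$.

Except in Section~\ref{ssec:large}, we work on the lattice, with $\delta$ sufficiently small given $L$. Constants $C,c>0$ may change from line to line and depend on $d,a,\lambda,H$, but never on $\delta$, $L$ or $\eps$. The estimates therefore pass to the limit $\delta\to0$.

\subsection{Main results: area of the hysteresis loop}

Let $h(t)=\eps t$ for $|t|\le H/\eps$, and start the process at time $-H/\eps$ from the equilibrium measure $\mu_{-H}$. The ascending branch of the loop and the equilibrium magnetisation are
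\[
 M_\eps(h)=\E\bigl[\phi_\square(h/\eps)\bigr]\;,\qquad \Meq(h)=\av{\phi_\square}_h\;.
\]
By symmetry, the descending branch is $-M_\eps(-h)$. Since $\Meq$ is odd, the area of the loop is
\begin{equation}\label{eq:area}
 \cA(\eps,L)=-2\int_{-H}^HM_\eps(h)\,\dd h=2\int_{-H}^H\bigl[\Meq(h)-M_\eps(h)\bigr]\dd h\;.
\end{equation}
The order-preserving property (A1) of Appendix~\ref{app:known} shows that the law $\nu_t$ of $\phi(t)$ is stochastically increasing in $t$, and that
\begin{equation}\label{eq:sandwich}
 \mu_{-H}\preceq\nu_t\preceq\mu_{\eps t}\;.
\end{equation}
In particular the last integrand in \eqref{eq:area} is nonnegative. Together with the moment bound (A7), the relation \eqref{eq:sandwich} also gives the convergence of $M_\eps$ as $\delta\to0$. We set
\[
 \ell_\eps=(\log\eps^{-1})^{1/(d-1)}\;.
\]

\begin{theorem}[Upper bound on the area]\label{thm:upper}
For all $a\in\R$ and $\lambda,H>0$, there is a constant $C$ such that for all $L$ and all $\eps\in(0,\frac12]$,
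\[
 \cA(\eps,L)\le\min\Bigl\{\frac{C}{\ell_\eps},\ \eps\,\e^{CL^{d-1}}\Bigr\}\;.
\]
\end{theorem}

\begin{theorem}[Lower bound on the area]\label{thm:lower}
There is a constant $a_0=a_0(d,\lambda)$ with the following property. For all $a\ge a_0$, $H>0$ and $k\ge1$, there are $c,C,\eps_0>0$ such that, if $\eps<\eps_0$ and
\begin{equation}\label{eq:range}
 L\ge C\ell_\eps\quad(d=2)\;,\qquad\qquad C\ell_\eps\le L\le\eps^{-k}\quad(d=3)\;,
\end{equation}
then $\cA(\eps,L)\ge c/\ell_\eps$.
\end{theorem}

Thus $\cA(\eps,L)\asymp1/\ell_\eps$ in the range \eqref{eq:range}. For $d=2$, one may let $L\to\infty$ before $\eps\to0$. The condition $L\ge C\ell_\eps$ has the right order, since Theorem~\ref{thm:upper} gives $\cA\le\sqrt\eps$ as soon as $L\le c\ell_\eps$.

\begin{remark}
After rescaling space and time, taking $a$ large is the same as taking $a=1$ and $\sigma$ small, but fixed, in \eqref{eq:intro}. Some condition on $a$ is needed: if the susceptibility is bounded uniformly in $L$, the proof of Theorem~\ref{thm:upper} combined with \cite{BD} gives $\cA\le C\eps$. We do not prove the lower bound for all $a$ above the critical value.
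\end{remark}

\subsection{Main results: switching field and lifetime of the metastable phase}

\begin{theorem}[Switching field]\label{thm:switch}
Under the assumptions of Theorem~\ref{thm:lower},
\begin{align*}
 \PP\{\phi_\square(h/\eps)>0\}&\le\tfrac14&&\text{for }-H\le h\le c/\ell_\eps\;,\\
 \PP\{\phi_\square(h/\eps)<0\}&\le\tfrac14&&\text{for }C/\ell_\eps\le h\le H\;.
\end{align*}
\end{theorem}

\begin{cor}[Lifetime in a constant field]\label{cor:life}
Let $a\ge a_0$. Start the process at time $0$ from $\mu_{-H}$, in a constant and sufficiently small field $h>0$. Assume that $L\ge C/h$ and, if $d=3$, that $L\le\exp(ch^{-2})$. Then $\PP\{\phi_\square(t)>0\}\le\frac14$ for $t\le\exp(ch^{-(d-1)})$, and $\PP\{\phi_\square(t)<0\}\le\frac14$ for $t\ge\exp(Ch^{-(d-1)})$.
\end{cor}

\subsection{Main results: a log-Sobolev inequality of surface order}

For probability measures $\nu=f\mu$, we denote the relative entropy and the Fisher information by
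\[
 \Ent(\nu|\mu)=\int\log f\,\dd\nu\;,\qquad I(\nu|\mu)=\int\|D\log f\|_{L^2}^2\,\dd\nu\;.
\]

\begin{theorem}[Log-Sobolev inequality]\label{thm:LSI}
For all $a\in\R$ and $\lambda>0$, there is a constant $C$ such that for all $L$, all sufficiently small $\delta$, all fields $g$ and all $\nu$,
\[
 \Ent(\nu|\mu_{0,g})\le\e^{CL^{d-1}}I(\nu|\mu_{0,g})\;.
\]
\end{theorem}

The inequality passes to the $\Phi^4_d$ measure for smooth cylindrical functions, and implies that the spectral gap is at least $\e^{-CL^{d-1}}$. The exponent $d-1$ is optimal by \cite{CGW}, see also Remark~\ref{rem:gap}.

\section{Proof of the upper bounds}\label{sec:upper}

\subsection{Noisy observations of the field}

Let $U\ge0$ be a function on $\Lambda$, and let $\xi$ be a white noise on $\Lambda$, independent of $\phi$. If $\phi$ has law $\mu_{V,g}$, then by Bayes' formula,
\begin{equation}\label{eq:Bayes}
 \text{the law of $\phi$ given }y=U\phi+U^{1/2}\xi\text{ is }\mu_{V+U,\,g+y}\;.
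\end{equation}
By (A3), the covariance kernel of $\mu_{V,g}$ lies between $0$ and $G_V$ for \emph{every} $g$. This bounds the second derivative of the logarithmic Laplace transform of $\int f\phi$. The variational formula for the entropy then yields
\begin{equation}\label{eq:subG}
 \Bigl(\int f\,[\nu(\phi)-\mu_{V,g}(\phi)]\Bigr)^2\le2\Bigl(\int|f|\,G_V|f|\Bigr)\Ent(\nu|\mu_{V,g})\;.
\end{equation}
Let $\LS(V)$ be the smallest constant such that $\Ent(\nu|\mu_{V,g})\le\LS(V)\,I(\nu|\mu_{V,g})$ for all $g$ and $\nu$. The following lemma is a form of the entropy conservation principle of \cite{CE}.

\begin{lemma}[Adding mass]\label{lem:mass}
Let $(V_t)_{0\le t\le T}$ be a nondecreasing Lipschitz family of mass profiles, and let $\alpha_t$ be the operator norm of $\dot V_t^{1/2}G_{V_t}\dot V_t^{1/2}$. Then
\[
 \LS(V_0)\le\LS(V_T)\exp\int_0^T\alpha_t\,\dd t\;.
\]
\end{lemma}

\begin{proof}
Let $\mu=\mu_{V_0,g}$ and $\nu=f\mu$. Draw $\phi$ from $\nu$, and observe $\dd y_t=\dot V_t\phi\,\dd t+\dot V_t^{1/2}\dd B_t$, where $y_0=0$ and $B$ is an independent cylindrical Wiener process. Let $\hat\nu_t$ be the law of $\phi$ given $(y_s)_{s\le t}$. Had $\phi$ been drawn from $\mu$, this law would be $\hat\mu_t=\mu_{V_t,g+y_t}$. Since $\dd\hat\nu_t/\dd\hat\mu_t$ is proportional to $f$, we have $\E I(\hat\nu_t|\hat\mu_t)=I(\nu|\mu)$.

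Put $\eta(t)=\E\Ent(\hat\nu_t|\hat\mu_t)$. By the chain rule for the entropy, $\eta(0)-\eta(t)$ is the relative entropy of the two laws of $(y_s)_{s\le t}$. Girsanov's theorem gives
\[
 \eta(0)-\eta(t)=\frac12\int_0^t\E\bigl\|\dot V_s^{1/2}[\hat\nu_s(\phi)-\hat\mu_s(\phi)]\bigr\|_{L^2}^2\,\dd s\;.
\]
By \eqref{eq:subG} we get $\dot\eta\ge-\alpha_t\eta$. It remains to note that $\eta(T)\le\LS(V_T)I(\nu|\mu)$.
\end{proof}

The next inequality plays the role of the Simon--Lieb inequality, but involves no boundary.

\begin{lemma}[Resolvent inequality]\label{lem:res}
Let $U,f\ge0$, and let $u$ be either $\av{\phi}_{V,f}$ or $G_Vf$. Then
\[
 u\le G_{V+U}(f+Uu)\;.
\]
By symmetry of the kernels, one also has $G_Vf\le G_{V+U}f+G_V(UG_{V+U}f)$.
\end{lemma}

\begin{proof}
Let $u=\av{\phi}_{V,f}$. By (A1), there are fields $\phi^-\le\phi^+$ with laws $\mu_{V,-f}$ and $\mu_{V,f}$. Set $g^\pm=\pm f+U\phi^\pm+U^{1/2}\xi$, so that $g^-\le g^+$. By \eqref{eq:Bayes} and (A3),
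\[
 2u=\E\bigl[\av{\phi}_{V+U,g^+}-\av{\phi}_{V+U,g^-}\bigr]\le G_{V+U}\,\E[g^+-g^-]=2G_{V+U}(f+Uu)\;.
\]
For $u=G_Vf$, apply this to the field $sf$, divide by $s$, and let $s\downarrow0$.
\end{proof}

\subsection{Screening by massive walls}

We write $G_t$ for $G_V$ when $V$ is equal to the constant $t$. The following lemma is proved in Appendix~\ref{app:tech}.

\begin{lemma}[Large mass]\label{lem:large}
There is a constant $t_0\ge1$ such that for $t_0\le t\le\frac12\delta^{-2}$,
\[
 \int G_t(0,x)\,\dd x\le\frac1t+\frac{C}{t^{3/2}}\;,\qquad \int G_t(0,x)\,\e^{c\sqrt t|x|}\,\dd x\le\frac Ct\;.
\]
Moreover, $\int G_t(0,x)^2\dd x\le Ct^{-1/2}$ and $\|G_t-\sC_m\|_\infty\le C$, for some $m$ with $m^2=t+O(\sqrt t)$.
\end{lemma}

At small mass we only use a local bound. By (A2), \eqref{eq:tent} and (A7), for every $V$ and every cell,
\begin{equation}\label{eq:local}
 \|G_V\one_\square\|_\infty\le\|G_0\one_\square\|_\infty\le C\;.
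\end{equation}

\begin{lemma}[Screening]\label{lem:screen}
Let $16t_0\le t\le\delta^{-2}$, and assume that $V\ge t/16$ on the ball of radius $t^{-1/4}$ around $x$. If $f\ge0$ and $u$ is either $\av{\phi}_{V,f}$ or $G_Vf$, then
\[
 u(x)\le\frac Ct\|f\|_\infty+C\e^{-ct^{1/4}}\|u\|_\infty\;.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:res} with $U=(t/16-V)_+$. This function is at most $t/16$ and vanishes on the ball. By (A2) we have $G_{V+U}\le G_{t/16}$, and Lemma~\ref{lem:large} gives the result.
\end{proof}

Fix a dyadic $\ell$ with $\ell_0\le\ell\le L$, where $\ell_0$ is a large constant. For dyadic $r\in[1,\ell]$, the hyperplanes $\{x_i\in r\Z\}$ cut the torus into \emph{$r$-blocks}. Let $\varrho_r(x)$ be the distance from $x$ to the union of these hyperplanes, and define the wall profile
\[
 U_r=\min\{\ell,\varrho_r^{-4}\}\;.
\]
The exponent $4$ is chosen so that the part of the wall with mass at least $t$ has thickness $t^{-1/4}$, which is much larger than the correlation length $t^{-1/2}$.

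\begin{lemma}[Confinement]\label{lem:conf}
Let $V\ge U_r$, and let $A\subset\Lambda$ meet at most $n\ge1$ cells in each $r$-block. Then $\|G_V\one_A\|_\infty\le Cn$. In particular, $\|G_V\|_{L^2\to L^2}\le Cr^d$.
\end{lemma}

\begin{proof}
Put $u=G_V\one_A$ and fix $x$. Let $Q$ be the union of the $r$-block containing $x$ and its neighbours. Let $V'$ be equal to $V$ on $Q$, and to $\max\{V,\ell\}$ outside $Q$. The function $U'=(\ell-V')_+$ is supported in $Q$, at distance at least $\ell^{-1/4}$ from $Q^c$, and $G_{V'+U'}\le G_\ell$. The last statement of Lemma~\ref{lem:res}, Lemma~\ref{lem:large} and \eqref{eq:local} give
\[
 G_{V'}\one_{Q^c}(x)\le G_\ell\one_{Q^c}(x)+G_{V'}(U'G_\ell\one_{Q^c})(x)\le C\e^{-c\ell^{1/4}}\bigl(1+G_{V'}\one_Q(x)\bigr)\le C\ell^d\e^{-c\ell^{1/4}}\;.
\]
We now apply Lemma~\ref{lem:res} with $U=V'-V\le\ell\one_{Q^c}$, and obtain
\[
 u(x)\le G_{V'}\one_{A\cap Q}(x)+(1+\ell\|u\|_\infty)\,G_{V'}\one_{Q^c}(x)\le Cn+\tfrac12\|u\|_\infty
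\]
if $\ell_0$ is large enough. Taking the supremum over $x$ proves the first claim. The second one follows from the choice $A=\Lambda$ and Schur's test.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:LSI}}

\begin{prop}[Log-Sobolev inequality with walls]\label{prop:walls}
One has $\LS(U_\ell)\le\e^{C\ell^{d-1}}$, uniformly in $L\ge\ell$.
\end{prop}

\begin{proof}
For $r\ge2$, we pass from $U_r$ to $U_{r/2}$ along the path
\[
 V_t=\max\bigl\{U_r,\ \min\{t,\varrho_{r/2}^{-4}\}\bigr\}\;,\qquad0\le t\le\ell\;.
\]
Then $\dot V_t\le\one_{A_t}$, where $A_t=\{\varrho_{r/2}\le t^{-1/4}\}$. By Schur's test, $\alpha_t\le\sup_{A_t}u_t$ with $u_t=G_{V_t}\one_{A_t}$. Lemma~\ref{lem:conf} gives
\begin{equation}\label{eq:ut}
 \|u_t\|_\infty\le Cr^{d-1}(1+t^{-1/4})\;.
\end{equation}
If $x\in A_t$, then $V_t\ge t/16$ on the ball of radius $t^{-1/4}$ around $x$. For $t\ge16t_0$, Lemma~\ref{lem:screen} thus yields $\alpha_t\le C/t+Cr^{d-1}\e^{-ct^{1/4}}$. Using \eqref{eq:ut} for smaller $t$, we get
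\[
 \int_0^\ell\alpha_t\,\dd t\le C(r^{d-1}+\log\ell)\;.
\]
We sum over $r=\ell,\ell/2,\dots,2$, and note that $(\log\ell)^2\le C\ell$. Lemma~\ref{lem:mass} shows that $\LS(U_\ell)\le\e^{C\ell^{d-1}}\LS(U_1)$.

Next we use the path $V_t=U_1+t$, up to $t_*=t_0+2|a|+2|b_\delta(1)|$. Note that $t_*\le C\delta^{-1}$. We have $\alpha_t\le C$ by Lemma~\ref{lem:conf}, and $\alpha_t\le t^{-1}+Ct^{-3/2}$ for $t\ge t_0$ by (A2) and Lemma~\ref{lem:large}. Hence $\LS(U_1)\le Ct_*\LS(U_1+t_*)$. The Hessian of $\cH_{U_1+t_*,g}$ is at least $t_*/2$, so that $\LS(U_1+t_*)\le1/t_*$ by the Bakry--\'Emery criterion. Therefore $\LS(U_1)\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LSI}]
If $L\ge\ell_0$, take $\ell=L$, and pass from $0$ to $U_L$ along $V_t=\min\{t,\varrho_L^{-4}\}$. The bound \eqref{eq:ut} with $r=L$ now follows directly from \eqref{eq:local}. The same computation gives $\LS(0)\le\e^{CL^{d-1}}\LS(U_L)$, and Proposition~\ref{prop:walls} concludes. If $L<\ell_0$, then $\|G_0\|\le C$ by \eqref{eq:local}, and the last step of the previous proof applies with $0$ in place of $U_1$.
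\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

By (A7), there is a constant $\bar M\ge1$ such that $\Meq(H)\le\bar M$ for all $L$ and $\delta$. Let $I_t=I(\nu_t|\mu_{\eps t})/|\Lambda|$. The Fokker--Planck equation of \eqref{eq:lattice} gives
\[
 \frac{1}{|\Lambda|}\frac{\dd}{\dd t}\Ent(\nu_t|\mu_{\eps t})=-I_t+\eps\bigl[\Meq(\eps t)-M_\eps(\eps t)\bigr]\;.
\]
The entropy is initially zero, so that $\int I_t\,\dd t\le\cA/2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:diss}
 \int_{-H}^HI_{h/\eps}^{1/2}\,\dd h\le(H\eps\cA)^{1/2}\;.
\end{equation}

Let $V=U_\ell$ and $h=\eps t$. Draw $\phi$ from $\nu_t$, and let $y=V\phi+V^{1/2}\xi$. As in the proof of Lemma~\ref{lem:mass}, the Fisher information of the law of $\phi$ given $y$, relative to $\mu_{V,h+y}$, has expectation $|\Lambda|I_t$. We apply Proposition~\ref{prop:walls}, and \eqref{eq:subG} with $f=1/|\Lambda|$ and $\|G_V\|\le C\ell^d$. This yields
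\[
 M_\eps(h)\ge\frac1{|\Lambda|}\E\av{\Phi}_{V,h+y}-\e^{C\ell^{d-1}}I_t^{1/2}\;.
\]
Let $\phi^-\le\phi^+$ have laws $\mu_{-H}$ and $\mu_H$, and put $y^\pm=V\phi^\pm+V^{1/2}\xi$. Since $\av{\Phi}_{V,h+y}$ increases with $y$, the relation \eqref{eq:sandwich} allows us to replace $y$ by $y^-$. The law of $y^-$ does not depend on $h$, so we can integrate over $h$. Together with \eqref{eq:diss}, this gives
\begin{equation}\label{eq:main}
 \frac{\cA}{2}\le-\frac{\E F(y^-)}{|\Lambda|}+\e^{C\ell^{d-1}}(H\eps\cA)^{1/2}\;,\qquad F(y)=\log\frac{Z(V,y+H)}{Z(V,y-H)}\;.
\end{equation}

The function $F$ is odd, and $y^+$ has the law of $-y^-$. By (A3),
\[
 0\le DF(y)=\av{\phi}_{V,y+H}-\av{\phi}_{V,y-H}\le2u\;,\qquad\text{where }u=\av{\phi}_{V,H}\;.
\]
It follows that
\[
 -\E F(y^-)=\frac12\E\bigl[F(y^+)-F(y^-)\bigr]\le\int uV\,\E[\phi^+-\phi^-]\le2\bar M\int uV\;.
\]
We have $u\le\bar M$ by (A2). If $V(x)=s\ge16t_0$, then $V\ge s/16$ on the ball of radius $s^{-1/4}$ around $x$, and Lemma~\ref{lem:screen} gives $u(x)\le C/s$. Therefore $uV\le C\min\{1,\varrho_\ell^{-4}\}$, and $\int uV\le C|\Lambda|/\ell$. Inserting this in \eqref{eq:main} and using Young's inequality, we obtain
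\begin{equation}\label{eq:final}
 \cA\le\frac C\ell+\eps\,\e^{C\ell^{d-1}}\qquad\text{for all dyadic }\ell\in[\ell_0,L]\;.
\end{equation}
The same argument with $V=0$, for which $F(y^-)=0$, together with Theorem~\ref{thm:LSI}, gives $\cA\le\eps\e^{CL^{d-1}}$.

Finally, let $\ell$ be the largest dyadic number such that $\e^{C\ell^{d-1}}\le\eps^{-1/2}$, so that $\ell\asymp\ell_\eps$. If $\ell>L$, then $\cA\le\sqrt\eps$. If $\ell_0\le\ell\le L$, we use \eqref{eq:final}. If $\ell<\ell_0$, the bound $\cA\le4H\bar M$ suffices. \qed

\section{Proof of the lower bounds}\label{sec:lower}

\subsection{A Peierls estimate}

Given $K\ge2$, we call a cell \emph{small} if $|\phi_\square|\le K$. We view the cells as vertices of the nearest-neighbour graph, and call an edge \emph{broken} if exactly one of its two cells satisfies $\phi_\square>0$. Estimates of the following type go back to \cite{GJS}, and to \cite{CGW} for $d=3$. Appendix~\ref{app:tech} contains a proof that is uniform in the mesh.

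\begin{lemma}\label{lem:Peierls}
For every $\tau>0$, there are $K\ge2$ and $a_0$ such that the following holds for $a\ge a_0$. Under $\mu_0$, any $n$ given cells are all small with probability at most $\e^{-\tau n}$, and any $n$ given edges are all broken with probability at most $\e^{-\tau n}$.
\end{lemma}

Let $\psi$ be a smooth odd function with $0\le\psi'\le1$ and $\psi=1$ on $[K,\infty)$. For an $\ell$-block $B$, we set
\[
 S_B=\ell^{-d}\sum_{\square\subset B}\psi(\phi_\square)\;.
\]
Consider the graph formed by the cells of $B$, without periodic edges. Its broken edges form an edge cut, which we decompose, by some fixed rule, into disjoint minimal cuts $\gamma$. Each $\gamma$ splits $B$ into two parts, and we denote by $v(\gamma)$ the number of cells in the smaller one. Let $X_B$ be the sum of the $v(\gamma)$ and the number of small cells in $B$. The cells lying outside all the smaller parts have the same sign, and therefore
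\begin{equation}\label{eq:SX}
 |S_B|\ge1-2\ell^{-d}X_B\;.
\end{equation}

\begin{lemma}\label{lem:contour}
If $\tau=\tau(d)$ is large enough, then for every dyadic $\ell\in[2,L]$,
\[
 \Bigl\langle\exp\Bigl\{\frac1\ell\sum_BX_B\Bigr\}\Bigr\rangle_0\le\exp\frac{|\Lambda|}{100\,\ell}\;.
\]
In particular, $\av{X_B}_0\le\ell^d/100$ by Jensen's inequality.
\end{lemma}

\begin{proof}
In this proof, constants depend only on $d$. The isoperimetric inequality in a cube gives $v(\gamma)\le C|\gamma|^{d/(d-1)}$, and hence also $v(\gamma)\le C\ell|\gamma|$. Thus
\[
 x_\gamma:=\e^{2v(\gamma)/\ell}-1\le C\ell^{-1}|\gamma|^2\e^{C|\gamma|}\;.
\]
A minimal cut is connected through plaquettes \cite{Timar}, so there are at most $C^n|\Lambda|$ such cuts of size $n$ in all blocks together. We expand the product of the $1+x_\gamma$ over the cuts that occur. Since these are disjoint, Lemma~\ref{lem:Peierls} gives
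\[
 \bigl\langle\e^{2\sum v(\gamma)/\ell}\bigr\rangle_0\le\prod_{\text{all }\gamma}\bigl(1+x_\gamma\e^{-\tau|\gamma|}\bigr)\le\exp\bigl\{C\e^{-\tau/2}|\Lambda|/\ell\bigr\}
\]
for large $\tau$. The number of small cells satisfies the same bound, with $\e^{2/\ell}-1$ in place of $x_\gamma$. The Cauchy--Schwarz inequality concludes.
\end{proof}

From now on, $\tau$, $K$ and $a_0$ are fixed by these two lemmas, and $a\ge a_0$.

\begin{remark}\label{rem:gap}
Taking $\ell=L$ gives $\mu_0(|S_\Lambda|\le0.9)\le\e^{-L^{d-1}/25}$. Testing the Poincar\'e inequality on a smooth odd function of $S_\Lambda$, constant on $[0.9,1]$, one recovers the upper bound of \cite{CGW} on the spectral gap.
\end{remark}

\subsection{A restricted ensemble}

We put $h_\ell=1/(200\bar M\ell)$, and increase $\ell_0$ so that $1/\ell_0\le H$.

\begin{prop}[Metastability]\label{prop:meta}
Let $\ell\in[\ell_0,L/2]$ be dyadic, and let $T=\exp(\ell^{d-1}/1000)$. If $d=3$, assume that $L\le T$. Start \eqref{eq:SPDE} at time $0$ from $\mu_{-H}$. If $\ell_0$ is large enough, and $h(s)\le h_\ell$ for all $s\le t\le T$, then
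\[
 \E\,\psi(\phi_\square(t))\le-\tfrac34\;.
\]
\end{prop}

We first prove this for $L\le T$. Let $\chi$ be smooth, with $0\le\chi'\le1$, $\chi=0$ on $(-\infty,-0.8]$ and $\chi(0.9)\ge1$. Define
\[
 \cU=\ell^{d-1}\sum_B\chi(S_B)\;,\qquad\mu'\propto\e^{-\cU}\mu_{h_\ell}\;.
\]
We have $0\le D\cU\le1/\ell\le H$. Therefore $\dd\mu'/\dd\mu_{-H}$ is increasing, and by (A1),
\begin{equation}\label{eq:dom}
 \mu_{-H}\preceq\mu'\;.
\end{equation}

\begin{lemma}\label{lem:bad}
For every $\ell$-block $B$, one has $\mu'(S_B\ge-0.9)\le9\exp(-\ell^{d-1}/100)$.
\end{lemma}

\begin{proof}
Let $N=(L/\ell)^d$ and $\Omega=\{S_B\ge-0.9\text{ for all }B\}$. The measure $\mu'$ is reflection positive with respect to the faces of the blocks. By the chessboard estimate (A6), it suffices to bound the $N$th root of
\[
 \mu'(\Omega)=\av{\e^{h_\ell\Phi-\cU}\one_\Omega}_0\big/\av{\e^{h_\ell\Phi-\cU}}_0\;.
\]
We will use that $\av{\e^{s\Phi}}_0\le\e^{|s|\bar M|\Lambda|}$ for $|s|\le H$.

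If $S_B\ge-0.9$, then either $\chi(S_B)\ge1$, or $X_B\ge\ell^d/20$ by \eqref{eq:SX}. Hence
\[
 \e^{-2\cU}\one_\Omega\le\e^{-\cU}\one_\Omega\le\prod_B\exp\{X_B/\ell-\ell^{d-1}/20\}\;.
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:contour}, the numerator is at most $\exp\{N\ell^{d-1}(\frac1{200}-\frac1{50})\}$.

The penalty vanishes on the event $\Omega'=\{S_B\le-0.8\text{ for all }B\}$. By \eqref{eq:SX}, Markov's inequality and symmetry, $\mu_0(S_B\le-0.8)\ge0.45$. The FKG inequality then gives $\mu_0(\Omega')\ge3^{-N}$. So the denominator is at least
\[
 \av{\e^{h_\ell\Phi}\one_{\Omega'}}_0\ge\mu_0(\Omega')^2\big/\av{\e^{-h_\ell\Phi}}_0\ge9^{-N}\e^{-N\ell^{d-1}/200}\;.
\]
Dividing the two bounds yields the claim.
\end{proof}

Let $\phi'$ be the stationary solution of
\begin{equation}\label{eq:pen}
 \dd\phi'=-D(\cH_{0,h_\ell}+\cU)(\phi')\,\dd t+\sqrt2\,\dd W\;,
\end{equation}
which is reversible with respect to $\mu'$. Let $f$ be a smooth function of $S_B$, equal to $0$ for $S_B\le-0.9$ and to $1$ for $S_B\ge-0.8$. Since $\|DS_B\|_{L^2}\le1$, we have $\mu'(\|Df\|_{L^2}^2)\le C\mu'(S_B\ge-0.9)$. The Lyons--Zheng decomposition \cite{LZ} expresses $f(\phi'(t))-f(\phi'(0))$ through a forward and a backward martingale on $[0,T]$, both of variance $2T\mu'(\|Df\|_{L^2}^2)$. Doob's inequality and Lemma~\ref{lem:bad} give
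\begin{equation}\label{eq:active}
 \PP\Bigl\{\sup_{t\le T}S_B(\phi'(t))>-0.8\Bigr\}\le CT\e^{-\ell^{d-1}/100}=CT^{-9}\;.
\end{equation}

Let $\phi''$ solve the equation without penalty, in the constant field $h_\ell$, with the same noise and initial condition as $\phi'$. By \eqref{eq:dom} and (A1), we can couple the solutions so that $\phi(t)\le\phi''(t)$. Since the law of $\phi(t)$ is translation invariant,
\begin{equation}\label{eq:compare}
 \E\,\psi(\phi_\square(t))=\E S_B(\phi(t))\le\E S_B(\phi''(t))\;,\qquad\text{while}\quad\E S_B(\phi'(t))\le-0.9+CT^{-10}\;.
\end{equation}
If $L\le T$, there are at most $T^3$ blocks. By \eqref{eq:active}, with probability at least $1-CT^{-6}$, the drift $D\cU(\phi')$ vanishes on $[0,T]$, and then $\phi''=\phi'$. This proves Proposition~\ref{prop:meta} for $L\le T$.

\subsection{Arbitrarily large tori in dimension two}\label{ssec:large}

On a larger torus the penalty does act somewhere, and we have to show that its effect propagates slowly. An estimate in the same spirit appears in \cite{BDW}. Let $d=2$, and let $\delta\to0$ in \eqref{eq:pen}, \eqref{eq:active} and \eqref{eq:compare}. The difference $w=\phi''-\phi'$ is a function, vanishes at time $0$, and solves
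\begin{equation}\label{eq:w}
 \partial_tw=\Delta w+a'w-\lambda\bigl(3\Wick{\phi'^2}\,w+3\phi'w^2+w^3\bigr)+\beta\;,\qquad\beta=D\cU(\phi')\in[0,1]\;.
\end{equation}
Here $a'$ is a bounded constant, which includes the finite part of the counterterm. By \eqref{eq:active}, with probability at least $1-CT^{-1}$, we have $\beta(t,x)=0$ for all $t\le T$ and $|x|\le T^4$.

Let $(\zeta_j)$ be a smooth partition of unity at unit scale, indexed by the integer points $j$ of the torus. Let $Q_j$ be a square of bounded size containing the support of $\zeta_j$, and put
\[
 N_j(t)=1+\|\zeta_j\phi'(t)\|_{\mathcal C^{-1/4}}+\|\zeta_j\Wick{\phi'(t)^2}\|_{\mathcal C^{-1/4}}\;.
\]
By (A7), all moments of $N_j(t)$ are bounded uniformly in $j,t,\ell,L$. Hence $\Xi(t)=\sup_jN_j(t)^8/(1+|j|)$ satisfies $\E\,\Xi(t)^3\le C\sum_j(1+|j|)^{-3}\le C$. It follows that $\int_0^T\Xi\,\dd t\le T^2$ with probability at least $1-CT^{-1}$.

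We use the interpolation inequality $|\int fg|\le C\|f\|_{\mathcal C^{-1/4}}\|g\|_{L^1}^{1/2}\|g\|_{W^{1,1}}^{1/2}$ on $Q_j$, with $g=w^2$ and $g=w^3$. For any $\eta>0$, it gives
\begin{align*}
 \Bigl|\int\zeta_j\Wick{\phi'^2}\,w^2\Bigr|+\Bigl|\int\zeta_j\phi'w^3\Bigr|
 &\le CN_j\bigl(\|w\|_{L^2}+\|w\|_{L^4}^2\bigr)\|w\|_{L^2}^{1/2}\|w\|_{H^1}^{1/2}\\
 &\le\eta\bigl(\|\nabla w\|_{L^2}^2+\|w\|_{L^4}^4\bigr)+C_\eta N_j^4\|w\|_{L^2}^2\;,
\end{align*}
where all norms are taken on $Q_j$. Consider the weight $\omega(t,x)=\exp\{-(1+t/T)(1+|x|)\}$. It satisfies $|\nabla\omega|\le C\omega$ for $t\le T$, so it can be inserted in the last inequality. Testing \eqref{eq:w} against $w\omega$, and choosing $\eta$ small, we obtain
\[
 \frac{\dd}{\dd t}\int w^2\omega\le\sum_j\Bigl(CN_j^4-\frac{c(1+|j|)}{T}\Bigr)\int_{Q_j}w^2\omega+\int\beta^2\omega\le CT\,\Xi\int w^2\omega+\int\beta^2\omega\;.
\]
In the last step we used $N_j^4\le(\Xi\,(1+|j|))^{1/2}$ and Young's inequality. On the two events above, Gronwall's lemma gives $\int w^2\omega\le CT\exp(CT^3-T^4/2)$ for all $t\le T$. For a block $B$ touching the origin, this implies $|S_B(\phi''(t))-S_B(\phi'(t))|\le T^{-1}$. Together with \eqref{eq:compare}, it completes the proof of Proposition~\ref{prop:meta}. \qed

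\subsection{Proof of Theorems~\ref{thm:lower} and~\ref{thm:switch}, and of Corollary~\ref{cor:life}}

Let $\ell\ge\ell_0$ be the smallest dyadic number such that $\exp(\ell^{d-1}/1000)\ge\max\{2H/\eps,\eps^{-k}\}$. Then $\ell\asymp\ell_\eps$, and the assumptions of Proposition~\ref{prop:meta} hold in the range \eqref{eq:range}. Thus $\E\psi(\phi_\square(h/\eps))\le-\frac34$ for all $h\le h_\ell$, which implies the first claim of Theorem~\ref{thm:switch}.

Since $\psi$ is $1$-Lipschitz, a monotone coupling in \eqref{eq:sandwich} shows that
\begin{equation}\label{eq:lag}
 0\le\av{\psi(\phi_\square)}_h-\E\,\psi(\phi_\square(h/\eps))\le\Meq(h)-M_\eps(h)\;.
\end{equation}
For $h\ge0$, we have $\av{\psi(\phi_\square)}_h\ge0$. So the right-hand side is at least $\frac34$ on $[0,h_\ell]$, and \eqref{eq:area} gives $\cA\ge\frac32h_\ell$. This proves Theorem~\ref{thm:lower}.

Now let $C/\ell_\eps\le h\le H$, with $C$ large. By Theorem~\ref{thm:upper}, there is an $h'\in[h/2,h]$ at which the right-hand side of \eqref{eq:lag} is at most $\cA/h\le\frac1{20}$. By (A1), $\mu_{h'}$ dominates the measure proportional to $\e^{h'|\Lambda|S_\Lambda}\mu_0$. Lemma~\ref{lem:contour} with $\ell=L$ and \eqref{eq:SX} give $\mu_0(S_\Lambda\ge0.9)\ge0.4$. By convexity of the logarithmic Laplace transform,
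\[
 \av{\psi(\phi_\square)}_{h'}\ge\frac{\log\av{\e^{h'|\Lambda|S_\Lambda}}_0}{h'|\Lambda|}\ge0.9-\frac1{h'|\Lambda|}\ge0.8\;.
\]
Since $\nu_t$ is increasing in $t$, we conclude that $\E\psi(\phi_\square(h/\eps))\ge\frac34$. This proves the second claim of Theorem~\ref{thm:switch}.

The first claim of Corollary~\ref{cor:life} is Proposition~\ref{prop:meta}, with the largest dyadic $\ell$ such that $h_\ell\ge h$. For the second one, choose $\eps$ such that $h=C/\ell_\eps$. By (A1), at all times $t\ge2H/\eps$, the solution in the constant field $h$ dominates the swept solution taken at the moment when its field reaches $h$. The previous paragraph applies to the latter. \qed

\appendix

\section{Correlation inequalities and a priori bounds}\label{app:known}

We use the following known facts. The Ising inequalities among them extend to $\mu_{V,g}$ by the approximation of \cite{SG}.

\begin{itemize}
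\item[(A1)] \emph{Monotonicity.} The measures $\mu_{V,g}$ satisfy the FKG inequality. Hence $\nu\succeq\mu_{V,g}$ if $\dd\nu/\dd\mu_{V,g}$ is increasing, and $\nu\preceq\mu_{V,g}$ if it is decreasing. The system \eqref{eq:lattice} is cooperative, so solutions driven by the same noise are increasing in the initial condition and in the field.

\item[(A2)] \emph{Griffiths' inequalities.} The kernel $G_V$, and $\av{\phi(x)}_{V,g}$ for $g\ge0$, are nonnegative and decreasing in $V$.

\item[(A3)] \emph{The Ding--Song--Sun inequality} \cite{DSS}. For arbitrary $g$ and for $f\ge0$,
\[
 0\le\av{\phi(x)}_{V,g+f}-\av{\phi(x)}_{V,g-f}\le2\av{\phi(x)}_{V,f}\;.
\]
Letting $f\to0$ gives $0\le\Cov_{V,g}(\phi(x),\phi(z))\le G_V(x,z)$.

\item[(A4)] \emph{The Lebowitz and skeleton inequalities} \cite{BFS}. For constant $V$ and $g=0$, the fourth cumulant satisfies
\[
 0\ge u_4(x_1,x_2,x_3,x_4)\ge-6\lambda\int\prod_{i=1}^4G_V(x_i,z)\,\dd z\;.
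\]

\item[(A5)] \emph{Weak coupling} (\cite{BFS}, and \cite{BD} for the torus). There are $\lambda_0,C>0$ such that for $a=-1$, $\lambda\le\lambda_0$, any mesh at most $1$ and any side length at least $1$,
\[
 \|G_0-\sC_1\|_{L^1}+\|G_0-\sC_1\|_{L^\infty}\le C\lambda\;.
\]

\item[(A6)] \emph{Reflection positivity} \cite{FSS,FL}. Cut the torus into $N>1$ dyadic cubes $Q$. Let $\mu$ be $\mu_{V,g}$ with constant $V$ and $g$, possibly multiplied by the same reflection-symmetric weight in each cube. Let $f_Q\ge0$ be the translates of a reflection-symmetric function of the field in one cube. Then for any family $\mathcal S$ of cubes, one has the chessboard estimate
\[
 \mu\Bigl(\prod_{Q\in\mathcal S}f_Q\Bigr)\le\mu\Bigl(\prod_{\text{all }Q}f_Q\Bigr)^{|\mathcal S|/N}\;.
\]
Moreover, if $\int f=0$, then $\av{\e^{\int f\phi}}_0\le\exp\{\frac12\int f(-\Delta)^{-1}f\}$ (Gaussian domination).

\item[(A7)] \emph{Moment bounds.} One has $\av{\phi_\square^2}_h\le C$ for $|h|\le H$, uniformly in $L$ and $\delta$, see \cite{GRS,Park,GH}. For $d=2$, a stationary solution of \eqref{eq:SPDE} is the sum of the stationary stochastic convolution and a remainder whose local $\mathcal C^{1/2}$-norm has moments of all orders, bounded uniformly in $L$ \cite{MW,MoW}. These estimates are pathwise. They remain valid if $h(t)$ is replaced by any uniformly bounded drift, since such a drift can be added to the Wick cube of the stochastic convolution.
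\end{itemize}

We also note an elementary bound. Let $V$ be constant, let $Q$ be a dyadic cube other than the whole torus, and put $g=\one_Q/|Q|$ and $\check g(x)=g(-x)$. Then
\begin{equation}\label{eq:tent}
 \|G_Vg\|_\infty\le2^d\av{\phi_Q^2}_{V,0}\;.
\end{equation}
Indeed, $g$ is bounded by a sum of $2^d$ translates of the tent function $g*\check g$. Moreover $G_V\ge0$, and $G_V*g*\check g$ is positive definite, hence maximal at the origin.

\section{Some technical proofs}\label{app:tech}

\subsection{Proof of Lemma~\ref{lem:large}}

We first work in the setting of (A5), write $G(x)=G_0(0,x)$ and $\sC=\sC_1$, and run a weighted version of the bootstrap argument of \cite{BFS}. Integration by parts and (A4) give
\[
 (-\Delta+1)G\le\delta_0+\eta G+6\lambda^2\Bigl(G^3-\delta_0\int G^3\Bigr)*G\;,
\]
where $\delta_0$ is the lattice Dirac mass and $\eta=3\lambda(\sC(0)-G(0))+6\lambda^2\int(G^3-\sC^3)$. By (A5), $|\eta|\le C\lambda^2$. The inequality is preserved under convolution with $\sC\ge0$.

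For $\kappa\in[0,\frac14]$, consider the submultiplicative norm $\|f\|_\kappa=\int|f|\e^{\kappa|x|}$. Standard bounds on the Green function give
\[
 \|\sC\|_\kappa\le C\;,\qquad\|\sC(\cdot-z)-\sC\|_\kappa\le C\min\{1,|z|\}\,\e^{\kappa|z|}\;.
\]
By (A5), we also have $G(z)\le C(1+|z|^{-1})$. Since $|z|^{-2}$ is locally integrable for $d=3$, and $G$ has only a logarithmic singularity for $d=2$, it follows that
\[
 \Bigl\|\sC*\Bigl(G^3-\delta_0\int G^3\Bigr)\Bigr\|_\kappa\le C\int G(z)^3\min\{1,|z|\}\,\e^{\kappa|z|}\,\dd z\le C(1+\|G\|_\kappa)\;.
\]
Therefore $\|G\|_\kappa\le C+C\lambda^2\|G\|_\kappa(1+\|G\|_\kappa)$. The left-hand side is continuous in $\kappa$, and at most $1+C\lambda$ for $\kappa=0$. For small $\lambda$, it must thus be bounded by a constant on all of $[0,\frac14]$.

We now return to general $a$ and $\lambda$. For $m\ge1$, the Fourier representation shows that $\|\sC_1-\sC_m\|_\infty\le Cm$, and hence $|b_\delta(1)-b_\delta(m)|\le Cm$. For large $t$, the equation
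\[
 t-a-b_\delta(1)=m^2-b_\delta(m)
\]
thus has a solution with $m^2=t+O(\sqrt t)$. Rescaling space by $m$ gives $G_t(0,x)=m^{d-2}G(mx)$, where $G$ is as above, with mesh $m\delta\le1$, side length $mL$ and coupling $\lambda m^{d-4}\le\lambda/m$. All claims follow from (A5) and the bound on $\|G\|_{1/4}$. \qed

\subsection{Proof of Lemma~\ref{lem:Peierls}}

The argument follows the ideas of \cite{FSS,FL}. Here constants depend only on $d$ and $\lambda$, and $\E_a$ denotes the expectation under $\mu_0$ with parameter $a$. Let $\Wick{\phi^2}=\phi^2-\sC_1(0)$ and $\rho(a)=\E_a\Wick{\phi(x)^2}$. By convexity of the free energy, for all $s\in\R$,
\begin{equation}\label{eq:convex}
 \E_a\,\e^{s\int\Wick{\phi^2}}\le\e^{s\rho(a+2s)|\Lambda|}\;.
\end{equation}

\emph{Step 1.} We show that $\rho(a)$ exceeds any given constant if $a$ is large and $\delta$ is small, uniformly in $L$. By Lemma~\ref{lem:large}, we can fix $a_1<0$ such that the two-point function $G$ under $\E_{a_1}$ satisfies $6\cdot4^d\lambda\int G^2\le1$, and $G\ge\sC_m-C$ for some bounded $m$. In particular, $\rho(a_1)\ge-C$.

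Let $Q$ be a dyadic cube of side $r\in[\delta,1]$, and put $g=\one_Q/|Q|$ and $c_r=\E_{a_1}\phi_Q^2$. Then $c_r\to\infty$ as $r\to0$, uniformly in $\delta\le r$. By (A4) and \eqref{eq:tent},
\[
 \Cov\bigl(\phi(x)^2,\phi_Q^2\bigr)\ge2(Gg)(x)^2-6\lambda\|Gg\|_\infty^2\int G^2\ge2(Gg)(x)^2-c_r^2\;.
\]
By Jensen's inequality, the average of the right-hand side over $x\in Q$ is at least $c_r^2$. So under the tilted measure with density $\phi_Q^2/c_r$, the mean of $\int_Q\Wick{\phi^2}$ is at least $r^d(\rho(a_1)+c_r)$. This measure has relative entropy at most $\log3$, because $\E_{a_1}\phi_Q^4\le3c_r^2$ by (A4). The variational formula for the entropy, the chessboard estimate and \eqref{eq:convex} give, for $s>0$,
\[
 sr^d\bigl(\rho(a_1)+c_r\bigr)-\log3\le\log\E_{a_1}\e^{s\int_Q\Wick{\phi^2}}\le sr^d\rho(a_1+2s)\;.
\]
It suffices to take first $r$ small, and then $s$ large.

\emph{Step 2.} Let $P$ be the orthogonal projection on functions that are constant on cells, and let $Y=\int\phi(1-P)\phi$. The Poincar\'e inequality on a cell gives $1-P\le-\frac14\Delta$. Therefore, on functions of mean zero, the operator $R=(-\Delta)^{-1/2}(1-P)(-\Delta)^{-1/2}$ satisfies
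\[
 0\le R\le\min\{\tfrac14,(-\Delta)^{-1}\}\ \text{ on each Fourier mode},\qquad R\le\tfrac14\;,\qquad R\le C(1-\Delta)^{-1}\;.
\]
The first bound refers to diagonal matrix elements. The last one follows by splitting a function into low and high frequencies. Since $d\le3$, we obtain $\Tr R\le(\sC_1(0)+C)|\Lambda|$ and $\Tr R^2\le C|\Lambda|$. Writing $\e^Y$ as a Gaussian average of exponentials of linear functionals, Gaussian domination yields
\[
 \E_a\,\e^Y\le\det(1-2R)^{-1/2}\le\e^{\Tr R+C\Tr R^2}\le\e^{(\sC_1(0)+C)|\Lambda|}\;.
\]
We have $\sum_\square\phi_\square^2=\int\Wick{\phi^2}-(Y-\sC_1(0)|\Lambda|)$. The Cauchy--Schwarz inequality and \eqref{eq:convex} with $s=-1$ give
\[
 \E_a\exp\Bigl\{-\frac12\sum_\square\phi_\square^2\Bigr\}\le\exp\Bigl\{\frac12\bigl(C-\rho(a-2)\bigr)|\Lambda|\Bigr\}\;.
\]
By the chessboard estimate, $n$ given cells are all small with probability at most
\begin{equation}\label{eq:small}
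 \exp\Bigl\{\frac n2\bigl(K^2+C-\rho(a-2)\bigr)\Bigr\}\;.
\end{equation}

\emph{Step 3.} For neighbouring cells, $\one_\square-\one_{\square'}$ is the divergence of a bounded vector field supported in $\square\cup\square'$. A sum $f$ of $n$ such differences over distinct edges, with arbitrary signs, thus satisfies $\int f(-\Delta)^{-1}f\le Cn$. By Gaussian domination, the probability that $|\phi_\square-\phi_{\square'}|>2K$ on $n$ given edges is at most $2^n\e^{-cK^2n}$.

A broken edge either satisfies $|\phi_\square-\phi_{\square'}|>2K$, or contains a small cell. If $n$ given edges are broken, then at least $n/2$ of them are of the first kind, or they contain at least $n/(4d)$ small cells. There are at most $C^n$ ways of choosing these edges or cells. We first take $K$ large, and then $a$ large in \eqref{eq:small}, using Step~1. This proves both claims. \qed

{\small
\begin{thebibliography}{99}
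\bibitem{BD} R.~Bauerschmidt and B.~Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. \emph{Comm. Pure Appl. Math.} 77, 2024. arXiv:2202.02295.
\bibitem{BDW} R.~Bauerschmidt, B.~Dagallier and H.~Weber. Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics. Preprint, 2025.
\bibitem{BG} N.~Berglund and B.~Gentz. The effect of additive noise on dynamical hysteresis. \emph{Nonlinearity} 15, 2002.
\bibitem{BN1} N.~Berglund and R.~Nader. Stochastic resonance in stochastic PDEs. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 11, 2023.
\bibitem{BN2} N.~Berglund and R.~Nader. Concentration estimates for slowly time-dependent singular SPDEs on the two-dimensional torus. arXiv preprint, 2022.
\bibitem{BFS} D.~Brydges, J.~Fr\"ohlich and A.~Sokal. A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories. \emph{Comm. Math. Phys.} 91, 1983.
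\bibitem{CGW} A.~Chandra, T.~Gunaratnam and H.~Weber. Phase transitions for $\phi^4_3$. \emph{Comm. Math. Phys.} 392, 2022.
\bibitem{CE} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{Proceedings of FOCS}, 2022.
\bibitem{DPD} G.~Da Prato and A.~Debussche. Strong solutions to the stochastic quantization equations. \emph{Ann. Probab.} 31, 2003.
\bibitem{DSS} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.
\bibitem{Faure} D.~Faure. Concentration around a stable equilibrium for the non-autonomous $\Phi^4_3$ model. Preprint, 2025.
\bibitem{FL} J.~Fr\"ohlich and E.~Lieb. Phase transitions in anisotropic lattice spin systems. \emph{Comm. Math. Phys.} 60, 1978.
\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.
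\bibitem{GJS} J.~Glimm, A.~Jaffe and T.~Spencer. Phase transitions for $\varphi^4_2$ quantum fields. \emph{Comm. Math. Phys.} 45, 1975.
\bibitem{GH} M.~Gubinelli and M.~Hofmanov\'a. A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory. \emph{Comm. Math. Phys.} 384, 2021.
\bibitem{GRS} F.~Guerra, L.~Rosen and B.~Simon. The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics. \emph{Ann. of Math.} 101, 1975.
\bibitem{Hairer} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} 198, 2014.
\bibitem{HM} M.~Hairer and K.~Matetski. Discretisations of rough stochastic PDEs. \emph{Ann. Probab.} 46, 2018.
\bibitem{JGRM} P.~Jung, G.~Gray, R.~Roy and P.~Mandel. Scaling law for dynamical hysteresis. \emph{Phys. Rev. Lett.} 65, 1990.
\bibitem{LZ} T.~Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.
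\bibitem{Mar} F.~Martinelli. Lectures on Glauber dynamics for discrete spin models. \emph{Lecture Notes in Math.} 1717, Springer, 1999.
\bibitem{MoW} A.~Moinat and H.~Weber. Space-time localisation for the dynamic $\Phi^4_3$ model. \emph{Comm. Pure Appl. Math.} 73, 2020.
\bibitem{MW} J.-C.~Mourrat and H.~Weber. Global well-posedness of the dynamic $\Phi^4$ model in the plane. \emph{Ann. Probab.} 45, 2017.
\bibitem{Park} Y.~M.~Park. Convergence of lattice approximations and infinite volume limit in the $(\lambda\phi^4-\sigma\phi^2-\mu\phi)_3$ field theory. \emph{J. Math. Phys.} 18, 1977.
\bibitem{RKP} M.~Rao, H.~R.~Krishnamurthy and R.~Pandit. Magnetic hysteresis in two model spin systems. \emph{Phys. Rev. B} 42, 1990.
\bibitem{Sch} R.~Schonmann. Slow droplet-driven relaxation of stochastic Ising models in the vicinity of the phase coexistence region. \emph{Comm. Math. Phys.} 161, 1994.
\bibitem{SS} R.~Schonmann and S.~Shlosman. Wulff droplets and the metastable relaxation of kinetic Ising models. \emph{Comm. Math. Phys.} 194, 1998.
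\bibitem{SRN} S.~Sides, P.~Rikvold and M.~Novotny. Kinetic Ising model in an oscillating field: Avrami theory for the hysteretic response and finite-size scaling for the dynamic phase transition. \emph{Phys. Rev. E} 59, 1999.
\bibitem{SG} B.~Simon and R.~Griffiths. The $(\phi^4)_2$ field theory as a classical Ising model. \emph{Comm. Math. Phys.} 33, 1973.
\bibitem{TD} P.~B.~Thomas and D.~Dhar. Hysteresis in isotropic spin systems. \emph{J. Phys. A} 26, 1993.
\bibitem{Timar} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141, 2013.
\bibitem{YZ} J.~Yang and F.~Zhong. Fixed points and crossovers for the hysteresis scaling of dynamic mean-field models. arXiv:2605.00567, 2026.
\bibitem{ZZ} R.~Zhu and X.~Zhu. Lattice approximation to the dynamical $\Phi^4_3$ model. \emph{Ann. Probab.} 46, 2018.
\end{thebibliography}
}

{\small\tableofcontents}

\end{document}
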